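# Mixing time of near-critical percolation on high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C_1$ be the largest component of bond percolation on the torus $\mathbb Z_n^d$ in high dimensions. Random walk on $\mathcal C_1$ mixes in time of order $n^2$ for fixed $p>p_c$, and of order $n^d$ in the critical window. For the Erdős–Rényi graph, the transition between the corresponding regimes was determined by Ding, Lubetzky and Peres. We determine it for the torus. If $p=p_c+\varepsilon$ with $n^{-d/3}\ll\varepsilon\le(\log n)^{-8}$, then the mixing time and the relaxation time on $\mathcal C_1$ are both of order
$$\varepsilon^{-2}n^2+\varepsilon^{-3}\log^2(\varepsilon^3n^d).$$
Thus the random graph formula holds on the lattice up to $\varepsilon\asymp n^{-2}\log^2n$, and fails beyond that point.

## 1. Introduction

The mixing time of random walk on a percolation cluster depends both on the large-scale conductivity of the cluster and on its worst local defects. Near the critical point the conductivity degenerates and the defects grow. This paper determines which effect prevails on a lattice above the upper critical dimension.

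On the complete graph the answer is known. The largest component of $\mathcal G(V,(1+\varepsilon)/V)$ has mixing time of order $\log^2V$ for fixed $\varepsilon>0$, by Fountoulakis and Reed [11] and Benjamini, Kozma and Wormald [4]. In the critical window the order is $V$, by Nachmias and Peres [23]. Ding, Lubetzky and Peres [9] found the order $\varepsilon^{-3}\log^2(\varepsilon^3V)$ in between. Their proof rests on an explicit contiguous model for the giant component, and no such model is available on a lattice.

Let $\mathbb T=\mathbb Z_n^d$ and $V=n^d$, and join two vertices if their $\ell_1$ distance is at most $L$. We call $\mathbb T$ *high-dimensional* if $L=1$ and $d\ge11$, or if $d>6$ and $L$ is a large constant. The critical two-point function of the infinite lattice is then of order $|x|^{2-d}$ [10, 13]. Write $p_c$ for the critical probability of that lattice.

For fixed $p>p_c$ the mixing time on $\mathcal C_1$ has order $n^2$ [5, 22]. In the critical window $|p-p_c|=O(V^{-1/3})$ it has order $V$ [7, 14, 23]. Much less is known in between. Blanc-Renaudie and Nachmias [6] found the component sizes when $(p-p_c)V^{1/3}\to\infty$ slowly enough. On $\mathbb Z^d$, Gu, Hutchcroft and Li [12] recently proved that the diffusivity of the infinite cluster is of order $(p-p_c)^2$. This is a large-time limit at fixed $p$, and does not bound the mixing time from a worst-case starting point. On the hypercube, the mixing time has been found in the slightly subcritical regime [16] and in the strictly supercritical regime [2].

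Our main result gives the order of the mixing time $t_{\rm mix}$ and the relaxation time $t_{\rm rel}$ above the critical window of the torus.

**Theorem 1 (The giant component).** *Consider percolation on a high-dimensional torus with $p=p_c+\varepsilon$, where $N=\varepsilon^3V\to\infty$ and $\varepsilon\le(\log n)^{-8}$. For the lazy random walk on $\mathcal C_1$, both $t_{\rm mix}$ and $t_{\rm rel}$ are of order*
$$t_*=\varepsilon^{-2}n^2+\varepsilon^{-3}\log^2N ,$$
*in the sense that $t_{\rm mix}/t_*$, $t_{\rm rel}/t_*$ and their reciprocals are tight. Moreover, for constants $c,C>0$ depending only on the lattice, $c\,\varepsilon^{-3}\log^2N\le t_{\rm mix}\le Ct_*$ with high probability (w.h.p.).*

The proof also identifies $\mathcal C_1$ and controls the other components. The orders of the component sizes in a similar range of $\varepsilon$ are announced in [6] as forthcoming work of Blanc-Renaudie.

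**Theorem 2 (The other components).** *Under the same assumptions, w.h.p. $|\mathcal C_1|\asymp\varepsilon V$, and every other component has $O(\varepsilon^{-2}\log N)$ vertices and mixing time $O(\varepsilon^{-3}\log^2N)$.*

Theorem 1 splits the slightly supercritical phase in two, at a point that does not depend on $d$.

- For $n^{-d/3}\ll\varepsilon\lesssim n^{-2}\log^2n$, the mixing time has the same order as on the random graph. It is the time needed to leave the deepest dangling trap.
- For $\varepsilon\gg n^{-2}\log^2n$, it is the time needed to cross the torus with diffusivity $\varepsilon^2$.

In particular, if $\varepsilon=n^{-\gamma}$ with $0<\gamma<d/3$, then $t_{\rm mix}=n^{\max(2+2\gamma,\,3\gamma)+o(1)}$. This joins the exponents $2$ and $d$. We use the assumption $\varepsilon\le(\log n)^{-8}$ to take union bounds over all correlation boxes, and do not treat the case where $\varepsilon$ tends to $0$ more slowly.

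As in [6, 12, 15], we join large clusters by sprinkling. As in [4, 11], we bound the mixing time through the expansion of connected sets. Two further ingredients replace the contiguous model of [9]. The first is a Janson-type bound showing that every small family of typical large subcritical clusters has many contacts with others (Section 3). The second is an encoding of sets of small capacity that has low entropy, even when they have many boundary edges (Section 4). Theorem 1 is proved in Section 5.

## 2. Preliminaries

### 2.1. Notation

Let $\Delta$ be the degree of $\mathbb T$, let $|x|$ be the graph distance from $0$ to $x$ in $\mathbb T$, and let $\langle x\rangle=|x|\vee1$. Functions on $\mathbb T$ act by convolution, so that $k1_S(w)=\sum_{z\in S}k(w-z)$ and $\tau^2=\tau*\tau$. We write $\varphi(S)=\sum_{z\in S}\varphi(z)$.

The cluster of $x$ is $\mathcal C(x)$. Its intrinsic ball of radius $r$ is $B(x,r)$, and $\operatorname{rad}(x)$ is the largest intrinsic distance from $x$. Percolation *off $S$* means percolation on $\mathbb T\setminus S$. The energy $\mathcal E(f)$ is the sum of $(f(x)-f(y))^2$ over all $p$-open edges $xy$. Until Section 3.4, constants depend only on the lattice unless a subscript says otherwise.

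### 2.2. Connection probabilities

**Theorem 2.1.** *Let $q=p_c-1/\chi$ with $1\ll\chi\ll V^{1/3}$. On $\mathbb T$, put $\tau(x)=\mathbb P_q(0\leftrightarrow x)$ and $g(x)=\langle x\rangle^{2-d}+\chi/V$.*

(a) *We have $\tau(x)\lesssim g(x)e^{-c|x|/\sqrt\chi}$ for all $x$, and $\tau(x)\gtrsim g(x)$ for $|x|\le c\sqrt\chi$.*

(b) *The $\mathbb P_q$-probability that $\mathcal C(0)$ reaches distance $r$ in $\mathbb T$ is $O(r^{-2}e^{-cr/\sqrt\chi})$.*

(c) *For all $p'$ and $k\geq 1$, $\mathbb P_{p'}(|\mathcal C(0)|\ge k)\lesssim k^{-1/2}+(p'-p_c)_+$.*

The upper bound in (a), and part (b), follow from [18, Theorems 1.1–1.3]. Part (c) holds on $\mathbb Z^d$ [3, 17], and cluster sizes on $\mathbb T$ are dominated by those on $\mathbb Z^d$ [14].

For the lower bound in (a), [8, Theorem 1.2] states that at $p_c$, the points $0$ and $x$ are connected inside a box of radius $O(\langle x\rangle)$ with probability $\gtrsim\langle x\rangle^{2-d}$. By Russo's formula and the BK inequality, passing to $q$ loses at most $C\chi^{-1}\langle x\rangle^{4-d}$. If $\chi\le Cn^2$, the box embeds in $\mathbb T$ and $g(x)\asymp\langle x\rangle^{2-d}$, so this suffices. Otherwise use the plateau bound $\tau(x)\ge\tau^{\mathbb Z^d}_q(x)+c\chi/V$ of [18, Theorem 1.3], which holds outside a bounded set.

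Put $\bar g(x)=g(x)e^{-c|x|/(4\sqrt\chi)}$, with $c$ from the upper bound in (a), and $g_2(x)=\langle x\rangle^{4-d}+\chi^2/V$. Summation gives
$$\tau\lesssim\bar g\le g,\qquad\|\tau\|_1\asymp\|\bar g\|_1\asymp\chi,\qquad\tau*\bar g\lesssim g_2,\qquad\tau^2\lesssim\chi\bar g.\tag{2.1}$$
One of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$, so
$$\tau(x-z)\tau(z-y)\lesssim g(x-y)\,[\tau(x-z)+\tau(z-y)].\tag{2.2}$$
We also have a *maximum principle*: for $\mu\ge0$, the supremum of $g\mu$ is at most a constant times its maximum on the support of $\mu$. To see this, move to the nearest point of the support. The same holds for $g_2$.

The tree-graph inequality [1] gives, for $\varphi\ge0$,
$$\mathbb E_q\varphi(\mathcal C(y))^k\le k!(C\chi)^{k-1}\|\tau\varphi\|_\infty^k,\qquad\sum_y\mathbb E_q\varphi(\mathcal C(y))^k\le k!(C\chi)^k\|\varphi\|_1\|\tau\varphi\|_\infty^{k-1}.$$
Hence, whenever $\chi\|\tau\varphi\|_\infty\le c$,
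$$\mathbb E_q[e^{\varphi(\mathcal C(y))}-1]\lesssim\|\tau\varphi\|_\infty,\qquad\sum_y\mathbb E_q[e^{\varphi(\mathcal C(y))}-1]\lesssim\chi\|\varphi\|_1.\tag{2.3}$$

### 2.3. Volumes of intrinsic balls

The next lemma uses the thin-level argument of [20, 23].

**Lemma 2.2.** *Let $r\le v\le r^2$ and $p'\le p_c+cr/v$. In every subgraph of $\mathbb T$,*
$$\mathbb P_{p'}(\operatorname{rad}(x)\ge r,\ |B(x,r)|\le v)\lesssim(r/v)e^{-cr^2/v}.$$

*Proof.* Let $\Gamma(u)$ be the supremum of $\mathbb P_{p'}(\operatorname{rad}(x)\ge u)$ over vertices and subgraphs. If $|\mathcal C(x)|\le au^2$, some level in $[u,2u]$ has at most $au$ vertices. Conditioning on the first such level and using Theorem 2.1(c) gives
$$\Gamma(3u)\le C/(\sqrt a\,u)+au\,\Gamma(u)^2\qquad(a\le1,\ p'\le p_c+1/u).$$
Taking $a=A^{-4/3}$ with $A$ large, induction gives $\Gamma(u)\le A/u$ along powers of $3$. Thus $\Gamma(u)\lesssim1/u$ whenever $p'\le p_c+1/u$.

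Let $u=\lceil Cv/r\rceil$, with $C$ chosen so that $(2v/r)\Gamma(u)\le1/e$. If $u\ge r/10$, use the bound on $\Gamma(r)$. Otherwise, note that on our event at least half of the first $r$ levels have at most $2v/r$ vertices. Select such levels successively, starting from level $u$ and leaving gaps of at least $u$. From each of them the exploration survives $u$ more levels with conditional probability at most $1/e$. The probability in question is therefore $O(\Gamma(u)e^{-r/(2u)})$. ∎

**Lemma 2.3.** *There is $c>0$ such that, for each fixed $a>0$ and $r=a\varepsilon^{-1}\log N$, the following holds w.h.p. in $p$-percolation. Every $x$ with $\operatorname{rad}(x)\ge r$ satisfies*
$$|B(x,r)|\ge v:=c(a\wedge a^2)\varepsilon^{-2}\log N .$$

*Proof.* Put $r_i=2^{-i}r$ and $v_i=8^{-i}v$. If $x$ violates the claim, take the largest $i$ with $|B(x,r_i)|<v_i$. Then $B(x,r_{i+1})$ has at least $v_{i+1}$ vertices $y$, and each satisfies $\operatorname{rad}(y)\ge r_{i+1}$ and $|B(y,r_{i+1})|<v_i$. By Lemma 2.2 and Markov's inequality, a violation has probability at most
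$$\sum_{i\ge0}CVrv^{-2}32^i\exp(-c'2^ir^2/v).$$
This is $o(1)$ for small $c$, since $Vrv^{-2}=O_a(N)$ and $r^2/v\ge c^{-1}\log N$. ∎

### 2.4. Mixing and hitting

Let $\pi$ be the stationary distribution of the lazy walk on a component. The mixing time is the first time at which the total-variation distance from $\pi$ is at most $1/4$ for every starting point. The relaxation time is the inverse spectral gap. Let $T_Z$ be the hitting time of $Z$. Since degrees are bounded,
$$\sup_f\frac{\min_a\sum_x(f(x)-a)^2}{\mathcal E(f)}\asymp t_{\rm rel}\lesssim t_{\rm mix}\lesssim\max_{x,\ \pi(Z)\ge1/4}\mathbf E_xT_Z.\tag{2.4}$$
The last inequality is due to Oliveira [24] and Peres and Sousi [25].

We use two more standard facts. By the commute time identity, $\mathbf E_xT_{U^c}\lesssim|U|\operatorname{dist}(x,U^c)$, where the distance is intrinsic. Also, the spectral radius of the killed Green operator is at most its $\ell^\infty$ norm, so
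$$\sum_xf(x)^2\lesssim\big(\max_x\mathbf E_xT_Z\big)\,\mathcal E(f)\qquad\text{if }f=0\text{ on }Z.\tag{2.5}$$

## 3. Contacts between subcritical clusters

Let $K$ be a large constant, to be chosen in Section 3.4. Put $\chi=K/\varepsilon$ and $q=p_c-1/\chi$. Write the $p$-configuration as $\omega_q\cup\sigma_1\cup\sigma_2$, where the three edge sets are independent Bernoulli percolations with parameters $q,s,s$. Then $s\chi\asymp K$. Let $\sigma=\sigma_1\cup\sigma_2$. We call the clusters of $\omega_q$ *blobs*.

Let $\ell=n\wedge\lfloor c_0\sqrt\chi\rfloor$, and partition $\mathbb T$ into a grid of *boxes* with sides in $[\ell,2\ell]$. Choose $c_0$ so small that the lower bound in Theorem 2.1(a) applies up to distance $5d\ell$. Put $M=\ell^d/\chi^3$. Either $M=N/K^3$, or $M^{2/d}\gtrsim\chi^{1-6/d}\ge(\log n)^{8/7}$. In both cases
$$M^{2/d}\gg\log N.\tag{3.1}$$
There are at most $N$ boxes.

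### 3.1. Blobs and ghost fields

For a blob $Q$ define
$$\|Q\|=|Q|/\chi^2+\operatorname{diam}(Q)/\chi+\operatorname{Diam}(Q)/\sqrt\chi,$$
where $\operatorname{diam}$ is intrinsic and $\operatorname{Diam}$ is measured in $\mathbb T$. Let $\bar{\mathbb E}_y$ be the supremum, over subgraphs of $\mathbb T$, of expectations of a function of the blob $Q$ of $y$. Let $\bar{\mathbb E}$ and $\bar{\mathbb P}$ include the supremum over $y$. Given some revealed blobs, the rest of $\omega_q$ is percolation off their union. Hence these suprema bound conditional expectations for the next blob revealed.

Theorem 2.1, (2.3) and Lemma 2.2 give $\bar{\mathbb P}(\|Q\|\ge t)\lesssim\chi^{-1}e^{-ct}$ for $t\ge1$. Together with Theorem 2.1(c), this yields $\lambda\in(0,1/2]$ such that
$$\bar{\mathbb E}\big[|Q|e^{2\lambda\|Q\|}\big]\lesssim\chi,\qquad\bar{\mathbb E}\big[|Q|\wedge a\chi^2\big]\lesssim\sqrt a\,\chi.\tag{3.2}$$

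For $\alpha:\mathbb T\to[0,\infty)$, place independent $\operatorname{Poisson}(\alpha(y))$ numbers of *$\alpha$-points* at the vertices $y$. Let $\mathcal G_\alpha$ be the union of the blobs containing such a point. Revealing these blobs one by one shows that, for any nonnegative function $F$ of a blob,
$$\mathbb E\exp\Big(\sum_{Q\subset\mathcal G_\alpha}F(Q)\Big)\le\exp\Big(\sum_y\alpha(y)\bar{\mathbb E}_y[e^{F(Q)}-1]\Big).\tag{3.3}$$

Our bound in the other direction is modelled on Janson's inequality [19]. A related disconnection estimate in terms of capacity appears in [21].

**Lemma 3.1.** *Consider $q$-percolation on a subgraph of $\mathbb T$ with two-point function $\tau'$. For all $\alpha,\beta\ge0$ we have $\mathbb Ee^{-\beta(\mathcal G_\alpha)}\le e^{-\mu}$, where*
$$\mu=\sum_{x,y}\alpha(x)\beta(y)\tau'(x,y)-\frac12\sum_z\tau\alpha(z)\,\tau\beta(z)\,\big(\tau\alpha(z)+\tau\beta(z)\big).$$

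*Proof.* Add independent $\beta$-points. Let $E_t$ be the event that $\mathcal G_{t\alpha}$ contains none of them, so that $\mathbb P(E_1)=\mathbb Ee^{-\beta(\mathcal G_\alpha)}$. Then
$$-\frac d{dt}\log\mathbb P(E_t)=\sum_x\alpha(x)\,\mathbb P(x\leftrightarrow\text{a }\beta\text{-point}\mid E_t).$$
Given $\mathcal G_{t\alpha}=S$ and $E_t$, the edges and $\beta$-points off $S$ have their original law. Use $1-e^{-u}\ge u-u^2/2$, the tree-graph inequality, and the BK inequality at a vertex where a path meets $S$. They show that $x$ is connected to a $\beta$-point off $S$ with probability at least
$$\sum_y\tau'(x,y)\beta(y)-\frac12\sum_z\tau(x-z)\big(\tau\beta(z)\big)^2-\sum_{z\in S}\tau(x-z)\tau\beta(z).$$
The event $E_t$ is decreasing, so Harris' inequality gives $\mathbb P(z\in\mathcal G_{t\alpha}\mid E_t)\le t\,\tau\alpha(z)$. Now integrate over $t\in[0,1]$. ∎

### 3.2. Regular blobs, seeds and ports

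Fix a small $\theta\in(0,1)$, depending only on the lattice; its role appears in (3.7). A vertex $x\in Q$ is *$A$-exposed* if some $w$ with $|w-x|\le A$ has $g1_Q(w)\le\theta$. Note that such a $w$ lies outside $Q$.

A blob $Q$ is *$A$-regular at the box $b$* if $\|Q\|\le A$ and $Q\cap b$ contains at least $\chi^2/A$ vertices that are $A$-exposed. It is *$A$-regular* if this holds at some box. These properties depend on $Q$ alone. Below, $o_A(1)$ denotes a quantity whose upper limit as $n\to\infty$ tends to $0$ as $A\to\infty$, uniformly in $K$.

**Lemma 3.2.** *For every box $b$, both*
$$\bar{\mathbb E}\big[|Q\cap b|e^{\lambda\|Q\|};\ Q\text{ is not $A$-regular at }b\big]\quad\text{and}\quad\bar{\mathbb E}\big[|Q|e^{\lambda\|Q\|};\ Q\text{ is not $A$-regular}\big]$$
*are at most $o_A(1)\chi$.*

*Proof.* By (3.2) and Cauchy–Schwarz we may omit the exponential. Let $X$ count the vertices of $Q$ that are not $A$-exposed. For such a vertex $x$, the average of $g1_Q(w)$ over $|w-x|\le A$ exceeds $\theta$. Since $\tau^2*g(v)\lesssim\langle v\rangle^{6-d}+1/M$, the tree-graph inequality gives
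$$\bar{\mathbb E}X\lesssim\chi(A^{6-d}+1/M).$$
Let $1\le A'\le A$. A blob with $\|Q\|\le A'$ meets $O(A'^d)$ boxes. So each of the two integrands is at most
$$|Q|1_{\{\|Q\|>A'\}}+CA'^d\,(|Q|\wedge\chi^2/A)+X.$$
Apply (3.2), let $A\to\infty$, and then let $A'\to\infty$. ∎

Theorem 2.1(c) gives $\bar{\mathbb P}(Q\text{ is $A$-regular})\le C_A/\chi$. Root each blob at one of its vertices in $b$, and reveal blobs one at a time. This gives
$$\mathbb E\,\#\{\text{families of $i$ blobs that are $A$-regular at }b\}\le(C_AM/i)^i.\tag{3.4}$$
In particular, w.h.p. each box has $O_A(M)$ such blobs.

For a small constant $\delta$, let $\mathcal G=\mathcal G_\alpha$ with $\alpha\equiv\delta/\chi^2$.

**Lemma 3.3.** *There are $A_0,\delta_0,c_*>0$ with the following property for each fixed $\delta\le\delta_0$. W.h.p. one can assign to the boxes $b$ disjoint families $\mathcal S_b$, each consisting of $m=\lfloor c_*\delta M\rfloor$ blobs of $\mathcal G$ that are $A_0$-regular at $b$.*

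*Proof.* Let $\mathcal G^b\subset\mathcal G$ be the union of the blobs of the $\alpha$-points in $b$. Apply Lemma 3.1 to $\delta\chi^{-2}1_b$ and $\delta_0\chi^{-2}1_b$. We obtain $\mu\ge(c-C\delta_0)\delta\delta_0M$. So for small $\delta_0$, except with probability $e^{-c'\delta M}$,
$$|\mathcal G^b\cap b|\ge c'\delta M\chi^2 .$$
Let $X$ be the part of this volume in blobs that are not $A_0$-regular at $b$. By (3.3) and Lemma 3.2, $\mathbb Ee^{\lambda X/\chi^2}\le\exp(o_{A_0}(1)\delta M)$. For large $A_0$, it follows that w.h.p. each box has at least $c'\delta M/(2A_0)$ suitable blobs. A blob is $A_0$-regular at no more than $A_0^2$ boxes, so Hall's theorem gives the disjoint families. ∎

Choose these families as a function of the blobs of $\mathcal G$, and call their members *seeds*.

Suppose $Q$ is $A$-regular at $b$. Fix $\lceil\chi^2/A\rceil$ of its exposed vertices in $b$. For each, fix a witness $w$ and a shortest path in $\mathbb T$ from $w$ to $Q$. We call this path a *port*. Its *base* is $w$, its *edge* is its last edge, and its *mouth* is its last vertex outside $Q$. At most $C_A$ ports share a base, an edge or a mouth.

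If $|S|\le M\chi^2$, splitting the sum at distance $(\chi|S|)^{1/d}$ from $w$ gives
$$g_21_S(w)\lesssim\chi\Big(\frac{|S|}{M\chi^2}\Big)^{2/d}\big(1+g1_S(w)\big).\tag{3.5}$$

**Lemma 3.4.** *There is a constant $C_1$, and for each $A'$ there is $R=R(A')$, with the following property. Fix $A\le A'$ and $\delta\le1$, and let $\mathcal L$ be the union of $\mathcal G$ and all $A'$-regular blobs. W.h.p., for every blob $Q$ that is $A$-regular at a box, each of the following holds for at least $9/10$ of its ports:*
$$\text{(P1)}\quad\bar g1_{\mathcal G\setminus Q}(w)\le C_1\delta,\qquad\qquad\text{(P2)}\quad\sum_{z\in\mathcal L\setminus Q,\ |z-w|\le\ell/R}\langle z-w\rangle^{2-d}\le\theta A'^{2-d}.$$

*Proof.* Condition on $Q$, and let $\rho$ count the bases of its ports, with multiplicity. Let $\varphi=k\rho$, where $k$ is either $\bar g$ or the kernel in (P2). In both cases $k\lesssim\bar g$. So (2.1), the maximum principle and (3.5) give $\|\tau\varphi\|_\infty\le C_A\chi M^{-2/d}$.

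Apply (3.3) and (2.3) off $Q$ to the function $c_AM^{2/d}\chi^{-2}\varphi$. For a constant intensity $\alpha\equiv a/\chi^2$ and any fixed $\eta\ge\|k\|_1/\chi$, we get
$$\mathbb P\big(\varphi(\mathcal G_\alpha\setminus Q)>Ca\eta\|\rho\|_1\mid Q\big)\le\exp(-c_{A,a,\eta}M^{2/d}).$$
If $a=A'$, each $A'$-regular blob belongs to $\mathcal G_\alpha$ with probability at least $1/2$, given $\omega_q$. By Jensen's inequality in the exponential moment, the same bound holds for the union of these blobs, with $C$ doubled.

Take $a=\delta$ and $\eta=C$ for (P1). Take $a=A'$ and $\eta=CR^{-2}$, with $R$ large, for (P2). Markov's inequality over the ports proves the claim for $Q$. A union bound using (3.1) and (3.4) completes the proof. ∎

Decrease $\delta_0$ so that $C_1\delta_0\le\theta$. Give each seed its ports with parameter $A_0$, and discard those that fail (P1). A *tentacle* of a seed is a blob outside $\mathcal G$ that contains the mouth of one of its remaining ports whose edge lies in $\sigma_1$. Let $\mathcal T(J)$ be the set of tentacles of a family $J$ of seeds. For families $I,I'$ of blobs, let $e(I,I')$ count the edges of $\mathbb T$ joining a blob of $I$ to a different blob of $I'$.

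### 3.3. The contact estimate

**Proposition 3.5.** *For each $A\ge A_0$ there are $\delta_1(A),c_1(A)>0$, independent of $\delta$ and $K$, such that the following holds w.h.p. if $\delta\le\delta_0$ and $s\chi\ge1/\delta$. Let $b,b'$ be equal or adjacent boxes. Let $I$ be any family of at most $\delta_1M$ blobs that are $A$-regular at $b$. Let $J\subset\mathcal S_{b'}$ satisfy $|J|\ge m/10$ and $|\mathcal S_{b'}\setminus J|\le10|I|$. Then*
$$e(I,\mathcal T(J))\ge c_1\chi|I|.$$

*Proof.* Let $i=|I|\ge1$. Identify $I$ with the union of its blobs, and put $S=\mathcal G\cup I$. Call a port of $I$ or $J$ *usable* if it satisfies (P1), and satisfies (P2) with $A'=A$ and with $S$ in place of $\mathcal L$. By Lemma 3.4, it suffices to consider pairs $(I,J)$ in which at least half of the ports of each blob are usable.

Condition on $\mathcal G$ and on the members of $I$ being blobs. This determines which ports are usable, and leaves $q$-percolation off $S$. We only use usable ports below.

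The kernel $g$ exceeds the kernel in (P2) by at most $CR^{d-2}\chi/\ell^d$. So for small $\delta_1$, every base $w$ satisfies
$$g1_I(w)\le2\theta+CR^{d-2}A\delta_1\le3\theta,\qquad\tau1_S(w)\lesssim\theta.\tag{3.6}$$
Let $\tau'$ be the two-point function off $S$. By the BK inequality, (2.2) and Theorem 2.1(a), two bases satisfy
$$\tau'(w,w')\ge\tau(w-w')-\sum_{z\in S}\tau(w-z)\tau(z-w')\ge(c-C\theta)g(w-w').\tag{3.7}$$
We chose $\theta$ so that $C\theta\le c/2$. By (P2), a port avoids $S$ up to its mouth. Harris' inequality therefore gives $\tau'(y,y')\ge c_Ag(y-y')$ for any two mouths.

Let $\alpha$ put mass $t_J$ at the mouth of each port of $J$, and let $\beta$ put mass $t_I$ at the mouth of each port of $I$, where
$$t_J=\frac a{\delta\chi},\qquad t_I=\frac a\chi\Big(\frac Mi\Big)^{2/d}$$
and $a=a(A)$ is small. Let $w$ be the base of a port of $Q$. By (2.1), (3.5), (3.6) and (P1),
$$\tau^21_I(w)\le C_A\chi(i/M)^{2/d},\qquad\tau^21_{\mathcal G}(w)\lesssim g_21_Q(w)+\chi\,\bar g1_{\mathcal G\setminus Q}(w)\lesssim\delta\chi .$$
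Moving the argument of $\tau^2$ by $O(A)$ changes it by a factor of at most $C_A$. Hence $\tau^2(\alpha+\beta)\le C_Aa$ at every mouth.

By (2.2), the subtracted term in Lemma 3.1 is now at most $C_Aa\sum_{y,y'}\alpha(y)\beta(y')g(y-y')$. For small $a$ this is at most half the main term. Since $g(y-y')\gtrsim\chi/\ell^d$, we obtain
$$\mu\ge c_A\,(t_Jm\chi^2)\,(t_Ii\chi^2)\,\frac\chi{\ell^d}\ge\mu_0:=c_A'\,i\,(M/i)^{2/d}.$$
Thus $\beta(\mathcal G_\alpha)\ge\mu_0/2$, except with conditional probability $e^{-\mu_0/2}$. Here $\mathcal G_\alpha$ is formed off $S$.

Since $C_At_J\le s$, the $\alpha$-points can be coupled with $\sigma_1$ so that $\mathcal G_\alpha$ consists of tentacles of $J$. On the event just described, $e(I,\mathcal T(J))\ge\mu_0/(C_At_I)\ge c_1\chi i$.

By (3.4), the expected number of choices of $b,b',I,J$ with $|I|=i$ is at most $CN(C_AM/i)^{11i}$. For small $\delta_1$, (3.1) gives
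$$\sum_{1\le i\le\delta_1M}N(C_AM/i)^{11i}\exp\big(-\tfrac12c_A'\,i(M/i)^{2/d}\big)=o(1).\qquad\blacksquare$$

### 3.4. Conductance between neighboring boxes

Fix $\delta\le\delta_0$ so that $m\le\delta_1(A_0)M$. Then fix $K$ so that
$$s\chi\ge1/\delta\qquad\text{and}\qquad c_1(A_0)s\chi\ge30.\tag{3.8}$$
From now on constants may depend on $\delta$ and $K$. Thus $\chi\asymp1/\varepsilon$ and $m\asymp M$.

Let $\mathcal E_b(f)$ be the energy on the edges within distance $C\sqrt\chi$ of $b$, for a large constant $C$. Then $\sum_b\mathcal E_b(f)\lesssim\mathcal E(f)$.

**Lemma 3.6.** *W.h.p. the following holds for all equal or adjacent boxes $b,b'$, all $f$, and all $u>u'$. Suppose that at least $m/5$ seeds of $b$ contain a vertex with $f\ge u$, and at least $m/5$ seeds of $b'$ contain a vertex with $f\le u'$. Then*
$$\mathcal E_b(f)\gtrsim m(u-u')^2/\chi.$$

*Proof.* Let $I\subset\mathcal S_b$ and $J\subset\mathcal S_{b'}$ have size at least $m/10$. By Proposition 3.5 and (3.8), the probability that no $\sigma_2$-edge joins $I$ to $\mathcal T(J)$ is at most $e^{-3m}$. There are $O(N4^m)$ such pairs, so w.h.p. all of them are joined.

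We next control the tentacles. For a tentacle $Q$ of $\mathcal S_{b'}$, let $X(Q)$ count the port edges of $\mathcal S_{b'}$ that lie in $\sigma_1$ and end in $Q$. Call $Q$ *bad* if $X(Q)+\|Q\|>A'$.

Condition on $\mathcal G$, and let $\varphi$ put mass $s$ at the mouth of each port of $\mathcal S_{b'}$. We have $g\lesssim\bar g$ at distances $O(\sqrt\chi)$. So (P1) and the maximum principle give $\|\tau\varphi\|_\infty\lesssim1/\chi$.

Test the port edges in order. When one lies in $\sigma_1$ and leads to an unrevealed blob $Q$, reveal $Q$ and test all port edges ending in it. Given $Q$, the variable $X(Q)-1$ is dominated by a binomial variable of mean at most $\varphi(Q)$. By (2.3) and the tail bound for $\|Q\|$, conditionally on the past,
$$\mathbb P(X(Q)+\|Q\|>t)\lesssim\chi^{-1}e^{-ct}\qquad(t\ge4).$$
There are $O(m\chi^2)$ port edges, each in $\sigma_1$ with probability $O(1/\chi)$. Hence
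$$\mathbb E\exp\Big(c'\sum_{Q\text{ bad}}X(Q)\Big)\le e^{o_{A'}(1)m}.$$
For large $A'$, w.h.p. at most $m/20$ seeds of each box have a bad tentacle. Discard these seeds of $b'$.

The first paragraph lets us greedily choose $\lfloor m/20\rfloor$ open paths from $\{f\ge u\}$ to $\{f\le u'\}$. Each runs through a seed of $b$, a tentacle that is not bad, and a seed of $b'$. The initial seeds are distinct, and so are the final seeds. Each path has length $O(\chi)$, and each edge lies on at most $A'+2$ paths. Apply Cauchy–Schwarz along each path and sum. ∎

## 4. Expansion of connected sets

### 4.1. Controlling the irregular blobs

By Lemma 3.2 we can fix $A\ge A_0$ such that
$$2s\Delta\,\bar{\mathbb E}\big[|Q|e^{\lambda\|Q\|};\ Q\text{ is not $A$-regular}\big]\le\tfrac14.\tag{4.1}$$
From now on *regular* means $A$-regular. Assign each regular blob to one box at which it is regular, with seeds assigned to their own boxes. W.h.p. there are $O(M)$ regular blobs per box, and $O(N)$ in total. A *bush* is a connected component of the graph formed by the irregular blobs and the $\sigma$-edges between them.

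A *chain* is a sequence of distinct blobs $Q_0,\dots,Q_{k+1}$, with $k\ge0$, together with $\sigma$-edges joining consecutive blobs, in which exactly the first and last blobs are regular. Its *weight* is $W=1+\sum_{i=1}^k(\|Q_i\|+\chi^{-1/2})$. Sum over the first edge and reveal the blobs in order. By (4.1),
$$\mathbb E\sum_{\text{chains}}e^{\lambda W}\lesssim V\cdot\chi^{-1}\cdot s\cdot\sum_{k\ge0}2^{-k}\cdot\chi^{-1}\lesssim N.\tag{4.2}$$
So w.h.p. every chain has weight $O(\log N)$.

Suppose that some blobs have been revealed, and that we have a list of $z$ untested edges leaving them. Consider the following *search*. Remove an edge from the list. If it leads to an unrevealed blob, test whether it lies in $\sigma$, and if so reveal that blob. If this blob is irregular, add its untested boundary edges to the list. Continue until the list is empty.

Let $Y$ be the number of regular blobs revealed by the search, plus $\chi^{-2}$ times the total volume of the irregular ones.

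**Lemma 4.1.** *There is $\lambda_1>0$ such that, conditionally on the past, $\mathbb Ee^{\lambda_1Y}\le\exp(\lambda z/(2\Delta\chi^2))$. Moreover, w.h.p. every bush has $O(\chi^2\log N)$ vertices.*

*Proof.* Let $\lambda_2=\lambda/(2\Delta\chi^2)$ and $\lambda_1\le\lambda/2$. Consider the exponential of $\lambda_1$ times the current value of $Y$ plus $\lambda_2$ times the current length of the list. By (4.1), one step multiplies it in conditional mean by at most
$$e^{-\lambda_2}\big(1+\lambda_2/2+C\lambda_1\chi^{-2}\big).$$
This is at most $1$ for small $\lambda_1$, which proves the first claim.

Now start from the blob of a vertex $x$. The first claim and (3.2) show that $x$ lies in a bush with at least $t\chi^2$ vertices with probability $O(\chi^{-1}e^{-\lambda_1t})$, for $t\ge1$. The expected number of such bushes is therefore $O(Ne^{-\lambda_1t})$. ∎

### 4.2. Explorations with few switches

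An *exploration* starts from a regular blob, its root, which is declared *followed*. Followed blobs are processed in order of discovery.

To process $Q$, run the search from its untested boundary edges. The *unit* of $Q$ consists of $Q$ and the irregular blobs just revealed. The regular blobs just revealed are its *children*. Take a breadth-first tree of each blob of the unit from its entry vertex, using a fixed vertex for the root. Join these trees by the edges through which the irregular blobs and the children were revealed. List the children in a depth-first order of the resulting tree, preceded by $Q$ itself.

Each child is now declared followed or unfollowed. This choice is arbitrary and may depend on the whole configuration. A *switch* is a consecutive pair in one of these lists, exactly one member of which is followed.

The *main phase* ends when all followed blobs have been processed. In a *final phase* we process each unfollowed child once, and follow nothing further.

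We will use the following observation. Suppose that $U$ is connected in the $p$-configuration and meets the root, and that every child meeting $U$ is followed. Then $U$ is covered by the units of the main phase.

Counting cuts that have few edges is a familiar way to prove isoperimetric inequalities in percolation; see [26]. Here we count switches instead, because their number is controlled by energy.

**Proposition 4.2.** *W.h.p. the following holds for every exploration. Let $k$ be the number of followed blobs, $j$ the number of switches, and $H$ the number of boxes with at least $m/5$ followed seeds. Then the units of the main phase have total volume $O(\chi^2(k+\log N))$, and*
$$k\lesssim j+mH+\log N.$$

*Proof.* Let $\nu$ be the number of children in the main phase, so that there are $\nu+1$ units in all. The positions of the switches form a *code*, which is a $j$-element subset of $\{1,\dots,\nu\}$. A root and a code determine an algorithm that uses only revealed information. For each $\zeta>0$ and large $C$,
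$$\sum_{X\subset\{1,\dots,\nu\}}e^{-C|X|}=(1+e^{-C})^\nu\le e^{\zeta\nu}.\tag{4.3}$$

*Step 1: upper bounds.* Fix a root and a code, and let $Y_i$ be the value of $Y$ for the $i$th unit. Regular blobs have $O(\chi^2)$ boundary edges, so Lemma 4.1 gives $\mathbb E[e^{\lambda_1Y_i}\mid\text{past}]\le C$.

Take a union bound over roots, over $\nu=O(N)$, over codes, and over sets $X$ of units, using (3.4) and (4.3). For each fixed $\zeta>0$, w.h.p. every exploration and every $X$ satisfy
$$\sum_{i\in X}Y_i\le\zeta\nu+C_\zeta(|X|+j+\log N).\tag{4.4}$$
Let $X$ be the set of main-phase units. The left side is at least $\nu$, while $|X|=k$ and $j\le3k$. So both $\nu$ and the left side are $O(k+\log N)$. This proves the volume bound.

Write $\mathsf R$ for any quantity that, for each fixed $\zeta>0$, is w.h.p. at most $\zeta k+C_\zeta(j+\log N)$ for all explorations. Every unfollowed child comes from one of the at most $j$ lists that contain a switch. By (4.4), the number of unfollowed children is $\mathsf R$. Applying (4.4) again to the final phase, the number of regular blobs that are revealed but not followed is also $\mathsf R$.

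*Step 2: few contacts are missed.* Let $\mathcal F$ be the family of followed blobs. Let $F$ be the set of seeds revealed in either phase, and $F^c$ the set of all other seeds. If a tentacle of a seed is revealed in the main phase, that tentacle becomes part of a unit, and so the seed belongs to $F$. We claim that
$$s\,e(\mathcal F,\mathcal T(F^c))\le2|F|+\mathsf R.\tag{4.5}$$

Condition on $\omega_q$, $\mathcal G$ and $\sigma_1$, and fix a root and a code. Count a main-phase test if its edge leads to an unrevealed tentacle of a seed that has not yet been *credited*. When a counted test succeeds, credit one such seed. Each counted test succeeds with conditional probability at least $s$, because of $\sigma_2$. Hence
$$\exp\big(\tfrac s2\,\#\{\text{counted tests}\}-\#\{\text{credited seeds}\}\big)$$
is a supermartingale. All credited seeds belong to $F$. Also, every edge from $\mathcal F$ to $\mathcal T(F^c)$ gives a counted test. A union bound using (4.3) proves (4.5).

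*Step 3: there are many contacts.* Let $F_b=F\cap\mathcal S_b$. Let $a_b$ be the number of followed seeds of $b$, and let $a=\sum_ba_b$. By Step 1, $|F|\le a+\mathsf R$. Call $b$ *saturated* if $|F_b|>m/2$. The number $H'$ of saturated boxes satisfies $mH'\le mH+\mathsf R$.

Suppose that $b$ is not saturated and $|F_b|\le10a_b$. Apply Proposition 3.5, with parameter $A_0$, to its followed seeds and $J=\mathcal S_b\setminus F_b$. By (3.8), the box contributes at least $30a_b$ to the left side of (4.5). All other boxes together contain at most $mH'+\mathsf R$ followed seeds. Thus $30(a-mH')\le2a+\mathsf R$, and so
$$|F|\lesssim mH+\mathsf R.\tag{4.6}$$

Now let $k_b$ count all followed blobs assigned to $b$. Since $k_b=O(M)$, we can choose a subfamily $I_b$ of them with $ck_b\le|I_b|\le\delta_1(A)M$. If $b$ is not saturated and $|F_b|\le10|I_b|$, then Proposition 3.5, with parameter $A$, shows that $b$ contributes at least $ck_b$ to the left side of (4.5). The remaining boxes have total $k_b$ at most $C(mH'+|F|)$.

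Together with (4.6), this gives $k\lesssim mH+\mathsf R$. Choose $\zeta$ small to conclude. ∎

Let $\kappa(U)$ be the number of regular blobs that meet $U$. Follow exactly these blobs, or use Lemma 4.1 if there are none. We find that w.h.p.
$$|U|\lesssim\chi^2(\kappa(U)+\log N)\qquad\text{for every connected }U.\tag{4.7}$$

*Proof of Theorem 2.* The indicator of a union of components has zero energy. By Lemma 3.6, the seeds of a box therefore cannot be split between two disjoint unions of components with at least $m/5$ seeds in each. So some component contains at least $m/5$ of them. By Lemma 3.6 again, any component with at least $m/5$ seeds of one box contains more than $4m/5$ seeds of every box.

There is thus exactly one such component. Its volume is $\gtrsim(V/\ell^d)m\chi^2\asymp\varepsilon V$, and is $O(\varepsilon V)$ by (4.7).

Any other component is a bush, or is covered by an exploration with $j=H=0$. So it has $O(\chi^2\log N)=o(\varepsilon V)$ vertices. Its diameter is $O(\chi\log N)$ by Lemma 2.3 with $a$ large. The bound on its mixing time follows from Section 2.4. ∎

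## 5. Random walk on the giant component

### 5.1. A capacity inequality

In this subsection and the next we work on the high-probability events above, and the arguments are deterministic. Call $Z\subset\mathcal C_1$ *substantial* if it meets at least $2/5$ of all the seeds.

**Lemma 5.1.** *Let $f:\mathbb T\to[0,1]$ equal $1$ on a connected set $U$, vanish outside a set $U^+$, and vanish on a substantial set. With $\kappa=\kappa(U^+)$,*
$$\kappa(U)\le\frac\kappa4+C\log N+C\chi\Big(\log N+(\kappa/m)^{2/d}\Big)\mathcal E(f).$$

*Proof.* Assume $\kappa(U)>0$, and put $\hat f(Q)=\max_Qf$. For a small constant $\gamma$, choose $z\in[1/4,3/4]$ such that at most $4\gamma\kappa$ regular blobs have $\hat f\in(z,z+\gamma]$. Explore from a regular blob meeting $U$, following exactly the children with $\hat f>z$. Then $\kappa(U)\le k\le\kappa$.

We first bound $j$. For a consecutive pair $Q,Q'$ in a list, join the maximum points of $f$ in $Q$ and $Q'$ by a path that uses the tree of the unit and geodesics inside $Q$ and $Q'$. By (4.2), this path has length $O(\chi\log N)$. Because the order is depth-first, each edge lies on a bounded number of these paths. Therefore
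$$\sum_{\text{consecutive pairs}}(\hat f(Q)-\hat f(Q'))^2\lesssim\chi\log N\cdot\mathcal E(f).$$
At a switch, either this difference has absolute value at least $\gamma$, or the followed blob has $\hat f\in(z,z+\gamma]$. Each blob lies in at most three pairs, so
$$j\lesssim\gamma\kappa+\gamma^{-2}\chi\log N\cdot\mathcal E(f).$$

We next bound $H$. Let $\phi(b)$ be the least $u$ such that at least $m/5$ seeds of $b$ contain a vertex with $f\le u$. Since $f$ vanishes on a substantial set, $\phi$ vanishes on at least a quarter of the boxes. Put $E=\chi\mathcal E(f)/m$. Lemma 3.6 gives
$$\sum_{b\sim b'}(\phi(b)-\phi(b'))^2\lesssim E .$$
The Sobolev inequality on the $d$-dimensional torus of boxes then gives $\#\{b:\phi(b)>1/8\}^{1-2/d}\lesssim E$.

If a box counted by $H$ has $\phi(b)\le1/8$, Lemma 3.6 with $b'=b$ gives $\mathcal E_b(f)\gtrsim m/\chi$. There are $O(E)$ such boxes. Altogether $H^{1-2/d}\lesssim E$. Since $H\le5\kappa/m$,
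$$mH\lesssim(\kappa/m)^{2/d}\chi\,\mathcal E(f).$$
Insert both bounds in Proposition 4.2, and choose $\gamma$ small. ∎

### 5.2. Proof of Theorem 1: upper bound

We first show that
$$\max_{x\in\mathcal C_1}\mathbf E_xT_Z\lesssim t_*\qquad\text{for every substantial }Z.\tag{5.1}$$
Let $h(x)=\mathbf E_xT_Z$, and let $x_0$ maximize $h$. For $0\le t<h(x_0)$, let $U_t$ be the component of $x_0$ in $\{h>t\}$. For $u>0$ put
$$f=\min\{1,(h-t)/u\}\,1_{U_t}.$$
Then $f=1$ on $U_{t+u}$. Outside $Z$ we have $\sum_{y\sim x}(h(x)-h(y))=2\deg(x)$, with neighbors and degrees taken in $\mathcal C_1$. Hence
$$\mathcal E(f)\le\frac1u\sum_{xy}(f(x)-f(y))(h(x)-h(y))\lesssim\frac{|U_t|}u.$$

Suppose that $\kappa(U_t)\ge C\log N$, with $C$ large. By (4.7) and Lemma 5.1, we have $\kappa(U_{t+u})\le\kappa(U_t)/2$ for
$$u=C'\chi^3\Big(\log N+(\kappa(U_t)/m)^{2/d}\Big).$$
Start at $t=0$, and iterate until $\kappa(U_t)<C\log N$ or $t\ge h(x_0)$. This takes $O(\log N)$ steps, and the second terms are bounded by a geometric series. Since $(N/m)^{2/d}\lesssim1+n^2/\chi$, the final level satisfies
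$$t\lesssim\chi^3\log^2N+\chi^2n^2\asymp t_*.$$
If $t<h(x_0)$, then $|U_t|\lesssim\chi^2\log N$ by (4.7). Lemma 2.3 with $a$ large gives $\operatorname{dist}(x_0,U_t^c)\lesssim\chi\log N$. Thus
$$h(x_0)-t\le\mathbf E_{x_0}T_{U_t^c}\lesssim\chi^3\log^2N,$$
which proves (5.1).

Now let $Z$ be any set with $\pi(Z)\ge1/4$, and again put $h(x)=\mathbf E_xT_Z$. Choose one vertex from each seed in $\mathcal C_1$, and let $u$ be a median of $h$ on these vertices. Since $\mathcal C_1$ contains more than $4/5$ of the seeds, both $\{h\le u\}$ and $\{h\ge u\}$ are substantial.

The first fact and (5.1) give $\max h\le u+Ct_*$. The second allows us to apply (2.5) and (5.1) to $(u-h)_+$, which equals $u$ on $Z$. We get
$$u^2|\mathcal C_1|\lesssim t_*\mathcal E(h)\lesssim t_*|\mathcal C_1|\max h .$$
So $u^2\lesssim t_*(u+t_*)$, and $\max h\lesssim t_*$. By (2.4), $t_{\rm mix}\lesssim t_*$. ∎

### 5.3. Proof of Theorem 1: lower bound from traps

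We show that w.h.p. $t_{\rm rel}\gtrsim\chi^3\log^2N$. Let $r=a\chi\log N$, where $a>0$ is a small constant. Until $a$ is fixed, other constants do not depend on it.

By (2.1) and the mean value theorem, there is $q'\in[p_c-C/r,\,p_c-1/r]$ at which the derivative of $\mathbb E_{q'}|\mathcal C(0)|$ is $\gtrsim r^2$. Note that $q<q'<p$.

Let $Q$ be a connected subgraph containing $x$. Call an edge $uv$, with $u\in Q$ and $v\notin Q$, *remote* if $x$ and $u$ are within distance $C_2r$ in $Q$ and are separated by at least $r/C_2$ bridges of $Q$. A *trap at $x$* is an open edge $uv$ with the following properties, where $Q$ is the cluster of $x$ after closing $uv$:

- the edge $uv$ is remote for $Q$;
- $\|Q\|\le\Lambda a\log N$;
- the ball $B(v,C_2r)$ off $Q$ has at least $r^2/C_3$ vertices.

The large constants $C_2,C_3,\Lambda$ are chosen in this order.

**Lemma 5.2.** *Let $S'\subset S$ satisfy $|S|\le\chi^2N^{3/4}$ and $|S'|\le\chi N^{3/4}$, and let $x$ be uniform in $\mathbb T$. With probability at least $r^{-1}N^{-Ca}$, $p$-percolation off $S$ has a trap at $x$ for which $Q$ has no $\mathbb T$-neighbor in $S'$.*

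*Proof.* For a possible cluster $Q$ of $x$ off $S$, put
$$\Psi(Q)=\sum_{uv\text{ remote}}\mathbb P_{q'}\big(|B(v,C_2r)|\ge r^2/C_3\text{ off }S\cup Q\big).$$
Then $\Psi(Q)\lesssim|Q|/r$ by Theorem 2.1(c). Expectations below include the average over $x$. We bound the mean of $\Psi(\mathcal C(x))$ at $q'$, then at $q$, and then at $p$.

Work first at $q'$ on all of $\mathbb T$. By Russo's formula, the expected number of pairs $(e,y)$ with $e$ open and pivotal for $x\leftrightarrow y$ is $\gtrsim r^2$. By the BK inequality,
$$\sum_y\mathbb E[\operatorname{dist}(x,y)^2;\,x\leftrightarrow y]\lesssim r^3 .$$
So for large $C_2$, the count remains $\gtrsim r^2$ if we require that $\operatorname{dist}(x,y)\le C_2r$ and that at least $r/C_2$ pivotal edges precede $e$. Choose geodesics in a translation-invariant way. The pairs whose geodesic meets $S$ contribute $O(r^3|S|/V)=o(r^2)$. Hence the same count off $S$ is $\gtrsim r^2$.

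Closing $e$, we obtain $\mathbb E_{q'}\sum_{uv\text{ remote}}X_v\gtrsim r^2$, where $X_v=|B(v,C_2r)|$ off $S\cup\mathcal C(x)$. The expected number of terms is $O(r)$. Given $\mathcal C(x)$, values of $X_v$ outside $[r^2/C_3,C_3r^2]$ contribute $O(r/\sqrt{C_3})$ to its mean, by Theorem 2.1(c) and the tree-graph inequality. For large $C_3$ this gives $\mathbb E_{q'}\Psi\gtrsim1$.

Thin the configuration from $q'$ to $q$. An edge $uv$ stays remote if a geodesic from $x$ to $u$ survives, which has probability at least $(q/q')^{C_2r}\ge N^{-Ca}$. Its term in $\Psi$ does not decrease. Thus $\mathbb E_q\Psi\gtrsim N^{-Ca}$.

Let $\Psi'$ be $\Psi$ restricted to clusters with $\|Q\|\le\Lambda a\log N$ and no neighbor in $S'$. By (3.2) and the bound $\mathbb E_q|\mathcal C(0)|^2\lesssim\chi^3$,
$$\mathbb E_q(\Psi-\Psi')\lesssim r^{-1}\big(\chi N^{-\lambda\Lambda a}+|S'|\chi^3/V\big).$$
For large $\Lambda$ and small $a$, we still have $\mathbb E_q\Psi'\gtrsim N^{-Ca}$.

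Let $\xi=1+(p-q)^2/(p(1-p))$ and $q''=q^2/(p\xi)\le q$. If the event $\{\mathcal C(x)=Q\}$ specifies the states of $i$ edges, its probabilities satisfy $\mathbb P_q^2/\mathbb P_p=\xi^i\,\mathbb P_{q''}$. On the support of $\Psi'$ we have $\xi^i\le N^{C\Lambda a}$. Cauchy–Schwarz gives
$$(\mathbb E_q\Psi')^2\le\mathbb E_p\Psi'\cdot N^{C\Lambda a}\,\mathbb E_{q''}\Psi',$$
and $\mathbb E_{q''}\Psi'\lesssim\chi/r\le1$. So $\mathbb E_p\Psi'\gtrsim N^{-C'a}$. Opening the remote edge and using $p>q'$, the expected number of traps of the required kind is $\gtrsim N^{-C'a}$.

The far side of a trap has at least $r^2/C_3>\Lambda r\chi$ vertices, so it cannot lie on the near side of another trap at $x$. All traps at $x$ therefore lie on one geodesic, and there are at most $C_2r+1$ of them. The lemma follows. ∎

Perform $\lceil\chi\sqrt N\rceil$ trials. In each, let $S$ be the set of vertices discovered so far. Choose a uniform vertex $x$ and a uniform integer $\rho\in[\Lambda'r,2\Lambda'r]$, where $\Lambda'=\Lambda+3C_2$. Reveal $B(x,\rho)$ off $S$ by breadth-first search in the $p$-configuration.

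Let $S'$ be the union of the outer spheres from earlier trials. Every edge from $S\setminus S'$ to $S^c$ is closed, and the edges off $S$ are unexamined. A trap as in Lemma 5.2 is therefore also a trap in $\mathbb T$, and the trial determines whether there is one.

Thinning along geodesics shows that the conditional mean of $|B(x,2\Lambda'r)|$ is at most $C(p/q)^{2\Lambda'r}\chi\le C\chi N^{Ca}$. Averaging over $\rho$, the outer sphere has mean size $O(N^{Ca})$. Fix $a$ small. Then w.h.p. the size bounds of Lemma 5.2 hold in all trials. While they hold, each trial succeeds with conditional probability at least $\chi^{-1}N^{-1/4}$. So w.h.p. a trap exists.

Its component has at least $r^2/C_3\gg\chi^2\log N$ vertices, so it is $\mathcal C_1$ by Theorem 2. Let $f$ equal $1$ on the side of $x$ up to the middle separating bridge, and decrease to $0$ in equal steps across the remaining bridges. Then $\mathcal E(f)\lesssim1/r$, and the support of $f$ has size $o(|\mathcal C_1|)$. Also $f=1$ on $B(x,r/(3C_2))$, which has $\gtrsim\chi^2\log N$ vertices by Lemma 2.3. By (2.4), $t_{\rm rel}\gtrsim\chi^3\log^2N$. ∎

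### 5.4. Proof of Theorem 1: diffusive lower bound

By Section 5.3, we may assume that $n\ge\sqrt\chi\log N$. We construct a test function of small energy. The gain of a factor $\varepsilon$ in (5.2) is analogous to the differential inequality for the conductivity in [12].

Let $\psi(x)=\cos(2\pi x_1/n)$. On each regular blob, let $f$ be the value of $\psi$ at one of its vertices. On a bush joined to a regular blob, let $f$ take the value of one such blob. Put $f=0$ elsewhere.

An open edge across which $f$ changes is the first edge of a chain whose end blobs carry the two values. The change is $O(W\sqrt\chi/n)$, where $W$ is the weight of the chain. By (4.2), $\mathbb E\,\mathcal E(f)\lesssim\chi N/n^2$.

Let $\bar f$ be the conditional expectation of $f$ given the $p$-configuration. The function $f$ changes across an open edge only if that edge is not in $\omega_q$. This has conditional probability $1-q/p=O(\varepsilon)$. Applying Cauchy–Schwarz on each edge,
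$$\mathbb E\,\mathcal E(\bar f)\lesssim\varepsilon\,\mathbb E\,\mathcal E(f)\lesssim N/n^2.\tag{5.2}$$

Start the computation in (4.2) from the blob of a fixed vertex $x$ instead. It gives
$$\mathbb E\big[|f(x)-\psi(x)|;\ \mathcal C(x)\text{ contains a regular blob}\big]\lesssim\chi^{-1}\sqrt\chi/n=o(\varepsilon).$$
W.h.p. $\mathcal C_1$ contains a regular blob and has $O(\varepsilon V)$ vertices. Since $|f|,|\psi|\le1$, Jensen's inequality shows that $\sum_{x\in\mathcal C_1}|\bar f(x)-\psi(x)|=o(\varepsilon V)$ in probability.

By the proof of Theorem 2, every box contains $\gtrsim m\chi^2\asymp\varepsilon\ell^d$ vertices of $\mathcal C_1$. Since $\ell=o(n)$, it follows that w.h.p.
$$\min_a\sum_{x\in\mathcal C_1}(\bar f(x)-a)^2\gtrsim\varepsilon V.$$
By (2.4), (5.2) and Markov's inequality, for every $\eta>0$,
$$\mathbb P\big(t_{\rm rel}\le\eta\,\varepsilon^{-2}n^2\big)\le C\eta+o(1).$$
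Together with Sections 5.2 and 5.3, this completes the proof of Theorem 1. ∎

## References

[1] M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[2] M. Anastos, S. Diskin, L. Lichev and M. Zhukovskii. Diameter and mixing time of the giant component in the percolated hypercube. arXiv:2510.13348.

[3] D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. *Ann. Probab.* 19 (1991).

[4] I. Benjamini, G. Kozma and N. Wormald. The mixing time of the giant component of a random graph. *Random Structures Algorithms* 45 (2014).

[5] I. Benjamini and E. Mossel. On the mixing time of a simple random walk on the super critical percolation cluster. *Probab. Theory Related Fields* 125 (2003).

[6] A. Blanc-Renaudie and A. Nachmias. Critical percolation on the discrete torus in high dimensions. arXiv:2512.19672.

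[7] C. Borgs, J. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs I. *Random Structures Algorithms* 27 (2005).

[8] S. Chatterjee and J. Hanson. Restricted percolation critical exponents in high dimensions. *Comm. Pure Appl. Math.* 73 (2020).

[9] J. Ding, E. Lubetzky and Y. Peres. Mixing time of near-critical random graphs. *Ann. Probab.* 40 (2012).

[10] R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).

[11] N. Fountoulakis and B. Reed. The evolution of the mixing rate of a simple random walk on the giant component of a random graph. *Random Structures Algorithms* 33 (2008).

[12] C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

[13] T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. *Ann. Probab.* 31 (2003).

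[14] M. Heydenreich and R. van der Hofstad. Random graph asymptotics on high-dimensional tori. I: *Comm. Math. Phys.* 270 (2007). II: *Probab. Theory Related Fields* 149 (2011).

[15] R. van der Hofstad and A. Nachmias. Hypercube percolation. *J. Eur. Math. Soc.* 19 (2017).

[16] T. Hulshof and A. Nachmias. Slightly subcritical hypercube percolation. *Random Structures Algorithms* 56 (2020).

[17] T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. *J. Stat. Phys.* 189 (2022).

[18] T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. *Ann. Probab.* 51 (2023).

[19] S. Janson. Poisson approximation for large deviations. *Random Structures Algorithms* 1 (1990).

[20] G. Kozma and A. Nachmias. The Alexander–Orbach conjecture holds in high dimensions. *Invent. Math.* 178 (2009).

[21] C. Martínez-Arevalo. Slightly supercritical one-arm for Bernoulli percolation in high dimensions. arXiv:2612.24361.

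[22] P. Mathieu and E. Remy. Isoperimetry and heat kernel decay on percolation clusters. *Ann. Probab.* 32 (2004).

[23] A. Nachmias and Y. Peres. Critical random graphs: diameter and mixing time. *Ann. Probab.* 36 (2008).

[24] R. I. Oliveira. Mixing and hitting times for finite Markov chains. *Electron. J. Probab.* 17 (2012).

[25] Y. Peres and P. Sousi. Mixing times are hitting times of large sets. *J. Theoret. Probab.* 28 (2015).

[26] G. Pete. A note on percolation on $\mathbb Z^d$: isoperimetric profile via exponential cluster repulsion. *Electron. Commun. Probab.* 13 (2008).
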